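\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\Ein}{Ein}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathscr F}
\newcommand{\D}{\mathscr D}
\newcommand{\A}{\mathscr A}
\newcommand{\eps}{\epsilon}

\begin{document}
\title[Three gravitational waves]{Determination of space-time structures from three gravitational waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of a theorem of Uhlmann and Wang: under a microlocal linearization stability condition, active measurements for the Einstein equations near a freely falling observer determine the metric, up to isometry, in a causal diamond. We use three waves, polarized so that they interact like a scalar field coupled to gravity in $2+1$ dimensions. The symbol of the outgoing wave is then a sum of three terms of the same sign, and it yields both the conformal class and the conformal factor. The proof allows conjugate points.
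\end{abstract}
\maketitle

\section{Introduction}

The Einstein equations
\[
\Ein(g)=T
\]
relate the metric $g$ of a four-dimensional space-time to the stress-energy tensor $T$. Suppose that an observer can add small sources to $T$ near a world line and record the resulting fields there. The inverse problem is to find the unperturbed metric in the region with which the observer can exchange signals. Uhlmann and Wang \cite[Theorem 2.1]{UW} showed that it is determined up to isometry, provided that enough singular sources are compatible with the conservation law. We give a simpler proof of their theorem, which also removes their assumption on conjugate points.

The problem and the method of interacting waves are due to Kurylev, Lassas and Uhlmann \cite{KLU1,KLU}. For the Einstein-scalar field equations, Kurylev, Lassas, Oksanen and Uhlmann \cite{KLOU} determined the conformal class, allowing conjugate points. Both \cite{KLOU} and \cite{UW} create a point source from four waves and then apply the reconstruction theorem for light observation sets of \cite{KLU}. The longest step in \cite{UW} is an asymptotic expansion of the fourth order symbol, with many cancellations, followed by an analyticity argument. The idea of reading the conformal factor from a symbol comes from Lassas, Uhlmann and Wang \cite{LUW}. For other equations, three waves are known to suffice. Our arrangement of rays is that of Chen, Lassas, Oksanen and Paternain \cite{CLOP}. Feizmohammadi, Lassas and Oksanen \cite{FLO} recover a conformal class from triple interactions; see also \cite{UYZ}.

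Our main observation is that three covectors and their sum have a common normal. If the waves are polarized along this normal, their symbols obey the Einstein equations with polarized $U(1)$ symmetry, and the interaction can be computed exactly in a few lines. The symmetry reduction itself is classical \cite{CB}. Luk and Van de Moortel \cite{LV} used it to study three impulsive waves in symmetric space-times, whereas here only the symbols are symmetric. The resulting expression is a case of the four-graviton amplitude known in physics \cite{DW}, and its independence of gauge is a Ward identity; we prove what we need of both. Since this expression never vanishes, the geometric part of the proof also becomes short. We use no lemma of \cite{UW} and no reconstruction theorem.

\section{The main result}

Let $(M,\hat g)$ be a smooth, time oriented, globally hyperbolic four-manifold of signature $(-,+,+,+)$. Write $M=\R\times\mathscr M$, with time function $t$, and $M(t_0)=\{t<t_0\}$. We identify vectors and covectors by $\hat g=\langle\cdot,\cdot\rangle$, and use the usual notation $\ll$, $\le$, $I^\pm$, $J^\pm$. A \emph{ray} is a future inextendible null geodesic with an initial point.

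We recall some causality theory \cite{BEE,ON}. The relation $\le$ is closed, strong causality holds, and $J^+(K)\cap J^-(K')$ is compact for compact $K,K'$. Rays leave every compact set. Along a null geodesic, the points conjugate to a given point are isolated. Finally, we have the shortcut principle:
\begin{itemize}
\item[(SC)] If $x\not\ll y$, then any causal curve from $x$ to $y$ is, up to parametrization, an unbroken null geodesic with no point conjugate to $x$ before $y$.
\end{itemize}

The forward problem, for a metric $g$ and fields $\psi=(\psi_1,\dots,\psi_L)$, is
\begin{equation}\label{fwd}
\begin{gathered}
\Ein(g)=\hat T(g,\psi)+\F,\qquad \square_g\psi+\mathscr V(\psi)=\F^\Psi\qquad\text{in }M(t_0),\\
(g,\psi)=(\hat g,\hat\psi)\quad\text{outside }J_g^+(\supp\overline\F),\qquad \overline\F=(\F,\F^\Psi).
\end{gathered}
\end{equation}
Here $\mathscr V$ is a given smooth potential. Assumption (A1) of \cite{UW}, the absence of conjugate points, will not be needed. We keep the other two.
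\begin{itemize}
\item[(A2)] $\hat T(g,\psi)$ depends smoothly on $g$ and $\psi$, and not on their derivatives.
\item[(A3)] The smooth fields $(\hat g,\hat\psi)$ solve the equations with $\overline\F=0$ for $t>0$.
\end{itemize}

Let $\mu:[-1,1]\to M$ be a future directed time-like geodesic starting on $\{t=0\}$, and let $V\subset M(t_0)$ be a relatively compact neighborhood of it. Let $\D(\delta;V)$ be the set of $C^4$ solutions $(g,\psi,\F)$ of \eqref{fwd} with $\overline\F$ compactly supported in $V$, $\|\F\|_{C^4}<\delta$ and $\|\psi-\hat\psi\|_{C^4}<\delta$. As in \cite[Sections 3 and 6]{UW}, solutions are understood to be perturbations of the background. Each has a representative in wave gauge, for which $t$ is still a time function.

Complete $\dot\mu(-1)$ to a frame. For a metric $g$, let $\mu_g$ be the geodesic with the initial data of $\mu$, and let $Z_1,Z_2,Z_3$ be the parallel transports of the added vectors. The Fermi chart is
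\[
\Phi_g(s,a)=\exp^g_{\mu_g(s)}\big(a^iZ_i(s)\big),\qquad a\in\R^3 .
\]
Measurements in $V$ are made in this chart, which is understood to cover $V$. The \emph{record} of a solution is the pull-back of $(g,\psi,\F)|_V$ by $\Phi_g$. It determines the pull-back of $\F^\Psi$ through \eqref{fwd}. Let $\D_F(\delta;V)$ be the set of records. The data in \cite{UW} also include the records of neighboring observers, which we do not use.

Fix $-1<s_-<s_+<1$, and put $p_\pm=\mu(s_\pm)$ and $D=I^+(p_-)\cap I^-(p_+)$. Primes will always refer to a second space-time.

\begin{theorem}\label{main}
Let $(M,\hat g,\hat\psi,\hat T)$ and $(M',\hat g',\hat\psi',\hat T')$ satisfy {\rm(A2)} and {\rm(A3)}. Suppose that, for some $\delta>0$,
\begin{enumerate}
\item both data sets satisfy the microlocal linearization stability condition of Definition \ref{mls};
\item $\D_F(\delta;V)=\D'_F(\delta;V')$.
\end{enumerate}
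Then there is a diffeomorphism $\Psi:D\to D'$ with $\Psi^*\hat g'=\hat g$.
\end{theorem}

The proof has three parts.

\emph{(1) Sources and linear waves: Sections \ref{wp} and \ref{lin}.} We recall the standard tools and superpose three sources.

\emph{(2) The interaction: Section \ref{int}.} We locate the new singularities and compute their symbol.

\emph{(3) The observations: Sections \ref{fermi} and \ref{inv}.} One component of this symbol is independent of coordinates. The time at which it arrives gives the conformal class, and its size gives the conformal factor.

Section \ref{scal} extends the proof to the stress-energy tensor of scalar fields.

\section{Well-posedness in wave gauge}\label{wp}

Let $\nabla$ be the connection of $\hat g$ and $\square=-\nabla^a\nabla_a$. Put
\[
H^c=g^{ab}(\Gamma^c_{ab}-\hat\Gamma^c_{ab}),\qquad \Ric_{\hat g}(g)=\Ric(g)-\tfrac12\mathcal L_Hg .
\]
The metric $g$ is in \emph{wave gauge} if $H=0$, that is, if the identity $(M,g)\to(M,\hat g)$ is a wave map. In this gauge, with $h=g-\hat g$ and $u=(h,\psi-\hat\psi)$, the system \eqref{fwd} gives
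\begin{equation}\label{red}
-g^{ab}\nabla_a\nabla_bu+\mathscr B(g;\nabla h,\nabla h)+\mathscr Z(x,u)=F,
\end{equation}
where $F=(2\F-(\tr_g\F)g,\ \F^\Psi)$. The term $\mathscr B$ is quadratic in $\nabla h$ and occurs only in the equation for $h$. In that equation, the first two terms are exactly the terms of $2\Ric_{\hat g}(g)$ which contain derivatives of $h$. The matter model and the background curvature enter only through the smooth function $\mathscr Z$, and $\mathscr Z(x,0)=0$. Thus the linearization of \eqref{red} at $u=0$ is
\[
P=\square+\text{terms of order zero}.
\]

We use two standard facts \cite{HKM,CB}.
\begin{itemize}
\item[(W1)] Let $F$ be small in $H^{15}$ and supported in a fixed compact subset of $\{0<t<t_0\}$. Then \eqref{red} has a unique solution on $M(t_0)$ vanishing for $t\le0$, and finite speed of propagation holds. The map $F\mapsto u\in C^6$ is of class $C^3$, since in the energy estimates each differentiation in $F$ costs one derivative.
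\item[(W2)] The same existence and uniqueness hold for \eqref{fwd} with $\Ric$ replaced by $\Ric_{\hat g}$. If the solution obeys the conservation law $\operatorname{div}_g(\hat T+\F)=0$, then $H$ solves a homogeneous linear wave equation and so vanishes. The solution then satisfies \eqref{fwd} and \eqref{red}.
\end{itemize}

\section{Microlocal linearization stability and linear waves}\label{lin}

A distribution is \emph{conormal to $S=\{x'=0\}$ at} $(x,\xi)\in N^*S\setminus0$ if, microlocally near that point, it equals $\int e^{ix'\cdot\theta}a(x,\theta)\,d\theta$ for a symbol $a$. Its principal symbol $\sigma$ at $(x,\xi)$ is the restriction of $a$ to the half-line $\R_+\xi$, modulo lower order terms. We use the same language for Lagrangian distributions. Half-densities and Maslov factors are trivialized in a fixed way, independent of the metric.

Let $\Sigma$ be the set of non-zero null covectors. The following is \cite[Definition 4.2]{UW}.

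\begin{definition}\label{mls}
The set $\D(\delta;V)$ satisfies the microlocal linearization stability condition if the following hold.
\begin{itemize}
\item[(S1)] Let $Y$ be a surface in a space-like hypersurface, let $(y,\eta)\in N^*Y\cap\Sigma$, and let $W\subset V$ be a compact neighborhood of $y$. Let $A$ be a symmetric tensor at $y$ with $A(\eta,\cdot)=0$. Then there is a family of solutions in $\D(\delta;V)$ whose sources $\overline\F_\eps$ are supported in $W$ and vanish for $\eps=0$, such that $\partial_\eps\overline\F_\eps|_{\eps=0}$ is conormal to $Y$, of order less than $-16$, and
$\sigma(\partial_\eps\F_\eps|_{\eps=0})(y,\eta)=A$.
\item[(S2)] The conservation law holds wherever the sources vanish.
\end{itemize}
\end{definition}

We read this definition as it is used in \cite[Sections 4 and 5]{UW}: the families are written in wave gauge, and (S2) is a property of the matter model, so it applies to superposed sources too. The definition in \cite{UW} leaves the topology of $\partial_\eps$ implicit. We take the sources to be $C^1$ in $\eps$ with values in $H^{15}$, which is the regularity that the bound on the order gives to their derivative at $\eps=0$.

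\subsection{Construction of the sources}\label{src}
Let $y_1,y_2,y_3\in V\cap\{t>0\}$ be pairwise causally unrelated. For each $j$ choose a space-like surface $Y_j$ through $y_j$, a null conormal $\eta_j$ at $y_j$, and a unit vector $\nu_j\perp\eta_j$. Choose compact neighborhoods $W_j$ of $y_j$ so small that they are pairwise causally unrelated and each $Y_j\cap W_j$ is acausal.

Apply (S1) with $A=\nu_j\otimes\nu_j$, and let $F^j_\eps$ be the corresponding right side of \eqref{red}. Then $f_j=\partial_\eps F^j_\eps|_{\eps=0}$ is conormal to $Y_j$. The metric part of its symbol at $(y_j,\eta_j)$ is $E(\nu_j)$, where
\[
E(\nu)=2\,\nu\otimes\nu-\hat g .
\]

For small $\eps=(\eps_1,\eps_2,\eps_3)$, solve the system in (W2) with source $F_\eps=\sum_jF^j_{\eps_j}$. By finite speed of propagation, the solution agrees near $W_j$ with the $j$-th family, so it obeys the conservation law there. Elsewhere it does so by (S2). We obtain an element of $\D(\delta;V)$ and a solution $u_\eps$ of \eqref{red}. For non-empty $I\subset\{1,2,3\}$, put
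\[
v_I=(h_I,\psi_I)=\Big(\prod_{j\in I}\partial_{\eps_j}\Big)u_\eps\Big|_{\eps=0}.
\]
With $Q$ the causal inverse of $P$, differentiation of \eqref{red} gives
\begin{equation}\label{hier}
v_j=Qf_j,\qquad v_I=QN_I\quad(|I|\ge2).
\end{equation}
Each term of $N_I$ is a product of factors $v_J$, where $J$ runs over a partition of $I$ into at least two sets. The coefficients are smooth, and each term carries at most two derivatives in total.

\subsection{Propagation and products}

\begin{lemma}\label{prop}
Let $f$ be supported in the causal future of a compact set.
\begin{itemize}
\item[(a)] $\WF(Qf)$ is contained in the union of $\WF(f)$ and the future bicharacteristics issuing from $\WF(f)\cap\Sigma$. If $f$ is conormal at $(x,\xi)\notin\Sigma$, then so is $Qf$, with symbol $\langle\xi,\xi\rangle^{-1}\sigma(f)$.
\item[(b)] Let $f$ be conormal at $(y,\eta)\in\Sigma$ to a space-like submanifold $S$. Let $(x,\xi)$ be a later point of the bicharacteristic through $(y,\eta)$. Suppose that, up to $(x,\xi)$, this bicharacteristic meets $\WF(f)$ only at $(y,\eta)$. Then $Qf$ is Lagrangian at $(x,\xi)$, associated with the flow-out of $N^*S\cap\Sigma$, and
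\[
\sigma(Qf)(x,\xi)=\alpha\,\Pi\,\sigma(f)(y,\eta).
\]
Here $\Pi$ is parallel transport, and $\alpha\ne0$ is the factor obtained for the scalar wave operator.
\item[(c)] If $\hat g$ is replaced by $\Omega^2\hat g$, the bicharacteristics are unchanged as curves in $T^*M$, and $\alpha$ is multiplied by $\Omega(x)^{-1}\Omega(y)^3$. If $\nu$ is $\hat g$-parallel along a null geodesic and orthogonal to it, then $\Omega^{-1}\nu$ is $\Omega^2\hat g$-parallel modulo the tangent direction.
\end{itemize}
\end{lemma}

\begin{proof}
Parts (a) and (b) are the standard theory of operators of real principal type \cite{DH,MU}; see \cite{CLOP,OZ} for bundles. It applies in (b) because a null vector is not tangent to $S$. In a frame parallel along the geodesic, the connection makes no contribution to the subprincipal symbol of $P$ on the bicharacteristic. So each component obeys the scalar transport equation. For (c), the scalar operators $\square_{\Omega^2\hat g}$ and $\Omega^{-3}\square_{\hat g}\,\Omega$ differ by a term of order zero. Also, the connection of $\Omega^2\hat g$ satisfies $\widetilde\nabla_{\dot\gamma}(\Omega^{-1}\nu)=\Omega^{-2}(\nu\Omega)\dot\gamma$.
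\end{proof}

We also use H\"ormander's theorem \cite[Theorem 8.2.10]{Ho}: if $\WF(u)\cap-\WF(w)=\emptyset$, then
\begin{equation}\label{hor}
\WF(uw)\subset\WF(u)\cup\WF(w)\cup\big(\WF(u)+\WF(w)\big).
\end{equation}
It has the following familiar consequence, cf.\ \cite{GU}.

\begin{lemma}\label{prod}
Let $S_1,S_2$ meet transversally at $q$. Suppose that $u_i$ is conormal to $S_i$ at $(q,\xi_i)$, and that the fiber of $\WF(u_i)$ over $q$ lies in $N_q^*S_i$, $i=1,2$. Then $u_1u_2$ is conormal to $S_1\cap S_2$ at $(q,\xi_1+\xi_2)$, with symbol $\sigma(u_1)(q,\xi_1)\,\sigma(u_2)(q,\xi_2)$.
\end{lemma}

\begin{proof}
The decomposition of $\xi_1+\xi_2$ in $N_q^*S_1\oplus N_q^*S_2$ is unique. By \eqref{hor}, we may therefore replace each $u_i$ by the oscillatory integral which represents it near $(q,\xi_i)$. The product then has amplitude $a_1(x,\theta_1)a_2(x,\theta_2)$, and this is a symbol in any cone where $|\theta_1|$ and $|\theta_2|$ are comparable.
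\end{proof}

\section{Nonlinear interaction of three waves}\label{int}

This section uses only \eqref{hier} and the properties of the $f_j$. Recall that two non-proportional null covectors have non-zero inner product, so their sum is not null. Hence three pairwise non-proportional null covectors are linearly independent.

\subsection{Location of the singularities}
Let $\Lambda_j\subset\Sigma$ be the union of the future bicharacteristics issuing from $N^*Y_j\cap\Sigma$ over $W_j$. Let $L_j$ be its projection to $M$.

\begin{lemma}\label{wf}
Let $\Lambda_I$ be the set of sums $\sum_{j\in J}\xi_j$ with $\emptyset\ne J\subset I$ and $\xi_j\in\Lambda_j$.
\begin{itemize}
\item[(a)] Away from $\bigcup W_j$, we have $\WF(v_I)\subset\Lambda_I$ for $|I|\le2$.
\item[(b)] A null covector in $\WF(N_{123})$ lies in some $\Lambda_j$ or over $L_1\cap L_2\cap L_3$.
\item[(c)] Let $z\notin\bigcup(L_j\cup W_j)$. Then $v_I$ is smooth near $z$ for $|I|\le2$. So is $v_{123}$, unless $z\in J^+(L_1\cap L_2)$.
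\end{itemize}
\end{lemma}

\begin{proof}
By induction, $v_I$ and $N_I$ are supported in $\bigcap_{j\in I}J^+(W_j)$. So every $N_I$ vanishes near $\bigcup W_j$, and away from this set $\WF(v_j)\subset\Lambda_j$. The sets $\Lambda_j=-\Lambda_j$ are disjoint, because no null geodesic meets two of the $W_j$. Thus none of the sums in question is zero, and \eqref{hor} gives $\WF(N_{jk})\subset\Lambda_{jk}$. Since $\Lambda_{jk}\cap\Sigma=\Lambda_j\cup\Lambda_k$, Lemma \ref{prop}(a) gives (a). Now \eqref{hor} gives $\WF(N_{123})\subset\Lambda_{123}$. This implies (b), and Lemma \ref{prop}(a) then gives (c).
\end{proof}

\subsection{Non-vanishing of the symbol}
We first compute with plane waves on Minkowski space $(\R^4,m)$. Let $\zeta_1,\zeta_2,\zeta_3$ be linearly independent null covectors whose sum $\zeta$ is null. They span a Lorentzian hyperplane, and we let $\nu$ be its unit normal. Put $c_{jk}=\langle\zeta_j,\zeta_k\rangle$ and
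\begin{equation}\label{amp}
\A=\frac{c_{12}c_{13}}{c_{23}}+\frac{c_{12}c_{23}}{c_{13}}+\frac{c_{13}c_{23}}{c_{12}} .
\end{equation}
All three terms have the sign of $c_{12}c_{13}c_{23}$. Hence $\A\ne0$.

Let $w_j=\eps_je^{i\zeta_j\cdot x}$, where the $\eps_j$ are formal variables with $\eps_j^2=0$. Write $w_I=\prod_{j\in I}w_j$ and $\zeta_I=\sum_{j\in I}\zeta_j$. Given symmetric tensors $A_1,A_2,A_3$, consider the equation
\begin{equation}\label{formal}
2\Ric_m(G)=R\,w_{123},\qquad G=m+\sum_IA_Iw_I .
\end{equation}
The linear part of $2\Ric_m$ multiplies $A_I$ by $\langle\zeta_I,\zeta_I\rangle$, which is non-zero for $|I|=2$ and zero otherwise. So \eqref{formal} determines the $A_{jk}$ and $R$ uniquely, and $A_{123}$ plays no role.

\begin{lemma}\label{alg}
If $A_j=E(\nu+b_j\zeta_j)$ with $b_j\in\R$, then $R(\nu+b\zeta,\nu+b\zeta)=\A$ for all $b\in\R$.
\end{lemma}

\begin{proof}
By uniqueness, it is enough to exhibit one solution of \eqref{formal}.

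\textbf{Step 1:} Suppose that all $b_j=0$. Choose coordinates with $\nu=dx^3$, so that $m=m_0+\nu\otimes\nu$. Let $\phi$ be a function, and $\kappa$ a metric, in the variables $x^0,x^1,x^2$. The warped product and conformal change formulas give
\begin{equation}\label{u1}
\begin{gathered}
G=e^{-2\phi}\kappa+e^{2\phi}\nu\otimes\nu,\\
\Ric(G)=\Ric(\kappa)-2\,d\phi\otimes d\phi+(\square_\kappa\phi)\,(e^{4\phi}\nu\otimes\nu-\kappa).
\end{gathered}
\end{equation}
Moreover, $|\det G|^{1/2}G^{ab}=|\det\kappa|^{1/2}\kappa^{ab}$ for $a,b\le2$. So $G$ is in wave gauge whenever $\kappa$ is. Take
\[
\phi=\tfrac12(w_1+w_2+w_3),\qquad
\kappa=m_0-\sum_{j<k}\frac{S_{jk}}{2c_{jk}}\,w_{jk},\qquad S_{jk}=\zeta_j\otimes\zeta_k+\zeta_k\otimes\zeta_j .
\]
Then the coefficient of $w_j$ in $G$ is $\nu\otimes\nu-m_0=E(\nu)$.

Terms quadratic in $\kappa-m_0$ vanish, since $\eps_j^2=0$. The identity
\[
S_{jk}(\zeta_{jk},\cdot)=c_{jk}\zeta_{jk}=\tfrac12(\tr S_{jk})\,\zeta_{jk}
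\]
therefore says that $\kappa$ is in wave gauge. Consequently
\begin{gather*}
\Ric(\kappa)=\tfrac12\square\kappa=-\tfrac12\sum_{j<k}S_{jk}w_{jk}=2\,d\phi\otimes d\phi,\\
\square_\kappa\phi=-\kappa^{ab}\partial_a\partial_b\phi
=\tfrac12\sum_{j<k}\frac{S_{jk}(\zeta_l,\zeta_l)}{2c_{jk}}\,w_{123}=\tfrac12\A\,w_{123},
\end{gather*}
where $l$ is the index other than $j,k$. By \eqref{u1}, $2\Ric_m(G)=2\Ric(G)=\A E(\nu)w_{123}$.

\textbf{Step 2:} In general,
\[
E(\nu+b_j\zeta_j)-E(\nu)=\zeta_j\otimes X_j+X_j\otimes\zeta_j,\qquad X_j=2b_j\nu+b_j^2\zeta_j .
\]
Pull back the metric of Step 1 by the formal map $x\mapsto x-i\sum X_jw_j+\sum X_{jk}w_{jk}$. This produces the required $A_j$. It leaves the Ricci tensor unchanged, because that tensor is a multiple of $w_{123}$. The new gauge vector $H$ has no $w_j$ term, as $\square w_j=0$. Its $w_{jk}$ coefficient is $-2c_{jk}X_{jk}$ plus terms independent of $X_{jk}$, and we choose $X_{jk}$ to make it vanish. Then $H$ is a multiple of $w_{123}$, and \eqref{formal} holds with
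\[
R=\A E(\nu)+\zeta\otimes X+X\otimes\zeta
\]
for some $X$. Evaluating on $\nu+b\zeta$, which is orthogonal to $\zeta$, gives $\A$.
\end{proof}

We return to $M$. Suppose that the bicharacteristics from $(y_j,\eta_j)$ reach covectors $\zeta_j$ at one point $q$, and that $\zeta=\zeta_1+\zeta_2+\zeta_3$ is null. Define $\nu$ and $\A$ as above, with $m=\hat g(q)$. Let $\gamma_0$ be the null geodesic through $(q,\zeta)$, and let $(z,\xi)$ be a later point of its bicharacteristic. We call this configuration \emph{clean} if:
\begin{itemize}
\item[(C1)] $z\notin\bigcup(L_j\cup W_j)$;
\item[(C2)] up to $z$, the geodesic $\gamma_0$ meets $L_1\cap L_2$ only at $q$;
\item[(C3)] near $q$, each $\Lambda_j$ is the conormal bundle of a hypersurface $K_j$;
\item[(C4)] the parallel transport of $\nu_j$ to $q$ lies in $\nu+\R\zeta_j$.
\end{itemize}

\begin{prop}\label{symb}
In a clean configuration, $h_{123}$ is Lagrangian at $(z,\xi)$. If $\nu_0\in T_zM$ is the parallel transport along $\gamma_0$ of a vector in $\nu+\R\zeta$, then
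\begin{equation}\label{key}
\sigma(h_{123})(\nu_0,\nu_0)=-\alpha_0\alpha_1\alpha_2\alpha_3\,\A\ne0 .
\end{equation}
Here $\alpha_j$ is the factor of Lemma \ref{prop}(b) from $y_j$ to $q$, and $\alpha_0$ is that from $q$ to $z$.
\end{prop}

\begin{proof}
By Lemma \ref{prop}(b), $v_j$ is conormal to $K_j$ at $(q,\zeta_j)$, and $\sigma(h_j)=\alpha_jA_j$ with $A_j$ as in Lemma \ref{alg}. The $K_j$ have independent normals at $q$. Put $K_I=\bigcap_{j\in I}K_j$. By Lemma \ref{wf}(a), we may apply Lemma \ref{prod} to every product in \eqref{hier}. Together with Lemma \ref{prop}(a), it shows in turn that $N_{jk}$, $v_{jk}$ and $N_{123}$ are conormal to the corresponding $K_I$ at $(q,\zeta_I)$.

Only terms with two derivatives contribute to the principal symbols. In the metric equation these come from $2\Ric_{\hat g}(g)$. To evaluate them, we freeze the coefficients at $q$, let $\nabla$ act on $h_I$ as $i\zeta_I$, and multiply symbols. These are exactly the rules for expanding \eqref{formal}. Hence $\sigma(h_{jk})=\alpha_j\alpha_kA_{jk}$, and the metric part of $\sigma(N_{123})$ is $-\alpha_1\alpha_2\alpha_3R$.

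The curve $K_{123}$ is tangent to $\nu$, so it is space-like near $q$. By (C1), (C2) and Lemma \ref{wf}(b), the bicharacteristic up to $(z,\xi)$ meets $\WF(N_{123})$ only at $(q,\zeta)$. Lemmas \ref{prop}(b) and \ref{alg} now give \eqref{key}.
\end{proof}

\subsection{Choice of the waves}

\begin{lemma}\label{clean}
Let $\gamma_1,\gamma_2$ be rays from causally unrelated points of $V\cap\{t>0\}$, which first meet at $q$. Let $z\in\partial J^+(q)$ lie on neither ray. Then there is a clean configuration for $q$ and $z$. The initial points and directions of all rays in $\Lambda_1\cup\Lambda_3$ can be taken arbitrarily close to those of $\gamma_1$, and likewise for $\Lambda_2$ and $\gamma_2$.
\end{lemma}

\begin{proof}
Let $\gamma_0$ be a null geodesic from $q$ to $z$. By (SC), it does not meet $\gamma_1$ again before $z$. So $q$ is the only common point of $\gamma_0,\gamma_1,\gamma_2$ in $J^-(z)$. For $j=1,2$, take $y_j\in\gamma_j$ near the initial point and not conjugate to $q$.

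The three tangents at $q$ span a Lorentzian hyperplane, whose null directions form a circle. Choose a fourth direction on this circle, close to that of $\gamma_1$. Let $\gamma_3$ be its geodesic, and let $y_3\in\gamma_3$ satisfy $t(y_3)=t(y_1)$. Since $y_1$ is not conjugate to $q$, neither is $y_3$, and $y_3\neq y_1$. The three points $y_j$ are thus causally unrelated. Any three of the four directions are independent, so a tangent to $\gamma_0$ at $q$ splits as $\zeta_1+\zeta_2+\zeta_3$ with $\zeta_j\ne0$ tangent to $\gamma_j$. Define $\eta_j$ and $\nu_j$ by parallel transport of $\zeta_j$ and $\nu$ to $y_j$. This gives (C4).

It remains to choose $Y_j$, taking account of both families of its null normals. Take $x_j$ on the geodesic $\gamma_j$, slightly before $y_j$ and not conjugate to $q$. The rays from $x_j$ close to $\gamma_j$ sweep out, near $q$, a smooth null hypersurface transversal to $\gamma_0$. So do those from $y_j$. Hence there is a compact neighborhood $B$ of $q$ such that, among all these rays, only $\gamma_j$ meets $\gamma_0\cap B$, and only at $q$.

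Choose a ray $\beta_j\ne\gamma_j$ from $y_j$ close to $\gamma_j$. Let $Y_j$ be a space-like section of the light cone of $x_j$ which passes through $y_j$ and is orthogonal there to $\beta_j$. Its null normals are generators of that cone and rays close to $\beta_j$. If $W_j$ is small, the latter miss $\gamma_0\cap B$. This gives (C3), and (C2) within $B$. Condition (C1) and the rest of (C2) follow by compactness, if $\gamma_3$ and the $\beta_j$ were chosen close enough and the $W_j$ small enough.
\end{proof}

\section{Observations in Fermi coordinates}\label{fermi}

From now on we assume the hypotheses of Theorem \ref{main}. The records with zero source agree. So the background Fermi charts identify $V$ and $V'$ isometrically, and $\mu$ with $\mu'$. We first check that we may use the same wave gauge source in both space-times.

\begin{lemma}\label{same}
Each $x_0\in\mu((s_-,s_+))$ has a neighborhood $O\subset V\cap D\cap D'$ with the following properties. The two backgrounds induce the same causal relation on $O$. If $W_1,W_2,W_3\subset O$ and $\eps$ is small, then the solutions $u_\eps$, $u'_\eps$ of \eqref{red} on $M$, $M'$ with the source $F_\eps$ have the same record.
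\end{lemma}

\begin{proof}
Let $B\subset V$ be a small ball about $x_0$, in coordinates which include $t'$. By strong causality, we may assume that causal curves of either background with endpoints in $B$ stay in $V$. The causal relations then agree on $B$. Take $x_1=\mu(s_1)$ slightly before $x_0$, and put $B^-=B\cap\{t'<t'(x_1)\}$. Then $x_0$ lies in $I^+(x_1)$ and in the interior of the domain of dependence of $B^-$ in $B$. Take $O$ relatively compact in both sets. For small $\eps$, these inclusions persist for $g=g_\eps$. Also $g=\hat g$ on $B^-$ and near $\mu([-1,s_1])$.

By hypothesis, some solution on $M'$ has the same record as $u_\eps$. Write it in wave gauge, with metric $g'$ and source $F'$, and put $\chi=\Phi_{g'}\circ\Phi_g^{-1}$. Then $\chi^*g'=g$ and $F'=\chi_*F_\eps$. In particular, $\supp F'$ lies in the chronological future of $\chi(x_1)$, so $g'=\hat g'$ where $t'\le t'(\chi(x_1))$. This region contains the primed observer up to parameter $s_1$. Hence $\chi$ is the identity near $\mu([-1,s_1))$, and $\chi(x_1)=x_1$.

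Both metrics therefore equal $\hat g$ on the connected set $B^-$. An isometry is determined by its first jet at a point, so $\chi$ is the identity on $B^-$. Now $\chi$ and the identity are both wave maps $(B,g)\to(M',\hat g')$. By uniqueness for the wave map equation, they agree on $O$. Thus $F'=F_\eps$, and the primed solution is $u'_\eps$ by (W1).
\end{proof}

\begin{lemma}\label{gauge}
For sources as in Lemma \ref{same}, suppose that $v_I$ and $v'_I$ are smooth near $z\in V$ for $|I|\le2$, and that $h_{123}-h'_{123}$ is Lagrangian at $(z,\xi)$. Then
\[
\sigma(h_{123}-h'_{123})(\nu_0,\nu_0)=0\qquad\text{for all }\nu_0\perp\xi .
\]
\end{lemma}

\begin{proof}
The maps $\chi_\eps=\Phi_{g'_\eps}\circ\Phi_{g_\eps}^{-1}$ satisfy $\chi_\eps^*g'_\eps=g_\eps$ near $z$, and $\chi_0$ is the identity. Let $X_I$ be their mixed derivatives at $\eps=0$ in local coordinates. These exist and are $C^1$, by (W1). Differentiating, we get
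\[
\mathcal L_{X_I}\hat g=h_I-h'_I+r_I,
\]
where $r_I$ involves only $X_J$, $h'_J$ with $J\subsetneq I$, and their derivatives. The operator $X\mapsto\mathcal L_X\hat g$ has the injective symbol $X\mapsto i(\xi\otimes X+X\otimes\xi)$, so it has a pseudodifferential left parametrix. By induction, $X_I$ is smooth near $z$ for $|I|\le2$, and hence so is $r_{123}$. The parametrix then shows that $X=X_{123}$ is Lagrangian at $(z,\xi)$. Therefore $\sigma(h_{123}-h'_{123})=i(\xi\otimes\sigma(X)+\sigma(X)\otimes\xi)$.
\end{proof}

\section{The inverse problem}\label{inv}

Let $\mu_a(s)=\Phi_{\hat g}(s,a)$ for $|a|<r$. Take $r$ so small that these curves are time-like and lie in $V$, and that $\mu_a(-1)\ll p_-$ and $p_+\ll\mu_a(1)$ within $V$. Let $U$ be the open tube which they sweep out for $|s|<1$. For $q$ in the compact set $J^+(p_-)\cap J^-(p_+)$, define the \emph{arrival times}
\[
\tau_a(q)=\min\{s: q\le\mu_a(s)\}\in(-1,1).
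\]
They are continuous in $(a,q)$, because $\le$ is closed and $\ll$ is open. The set $\partial J^+(q)\cap U$ is the graph $s=\tau_a(q)$. The use of arrival times as coordinates in Step 2 below follows \cite{KLU}, and the description of $q$ by a pair of rays follows \cite{FLO}.

\begin{proof}[Proof of Theorem \ref{main}]
Call two rays $\gamma_1,\gamma_2$ in $M$ an \emph{admissible pair} if they start at causally unrelated points of one of the sets $O$ of Lemma \ref{same}. Let $\gamma'_1,\gamma'_2$ be the rays in $M'$ with the same initial data.

\smallskip
\textbf{Step 1: Arrival times.} Suppose that an admissible pair first meets at $q\in D$. We claim that $\gamma_1',\gamma_2'$ first meet at a point $q'\in D'$, and that
\begin{equation}\label{times}
\tau_a(q)=\tau'_a(q')\qquad\text{for all }a.
\end{equation}

For almost every $a$, the curve $\mu_a$ meets none of the four rays. Fix such an $a$ and let $z=\mu_a(\tau_a(q))$. Suppose that $\gamma_1'$ and $\gamma_2'$ do not meet in the causal past of $z$ in $M'$. By compactness, rays close to them do not meet there either, and they miss $z$. Take the sources of Lemma \ref{clean} this close. By Lemma \ref{wf}(c), all $v'_I$ are smooth near $z$, and so are the $v_I$ with $|I|\le2$. Then Lemma \ref{gauge} contradicts \eqref{key}.

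So $\gamma_1',\gamma_2'$ have a first meeting point $q'$, and $q'\le\mu_a(\tau_a(q))$ in $M'$. By continuity this holds for every $a$. Taking $a=0$ gives $q'\ll p_+$, and $O\subset D'$ gives $p_-\ll q'$. Thus $q'\in D'$ and $\tau'_a(q')\le\tau_a(q)$. Exchanging $M$ and $M'$ gives the opposite inequality.

\smallskip
\textbf{Step 2: The conformal class.} First, every $q\in D$ arises in Step 1. Let $x_0$ be the last point of $\mu$ in $J^-(q)$, and let $O$ be its neighborhood from Lemma \ref{same}. Then $\partial J^-(q)\cap O$ is a non-empty topological hypersurface. Choose $y_1\ne q$ in it, and a ray $\gamma_1$ from $y_1$ through $q$. Move $y_1$ slightly towards $q$. By (SC), $\gamma_1$ is now the only causal curve from $y_1$ to $q$. Choose $y_2$ in the same hypersurface, off the maximal extension of $\gamma_1$, and a ray $\gamma_2$ from $y_2$ through $q$. By (SC) and this uniqueness, the pair is admissible and first meets at $q$.

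Second, the arrival times separate the points of $J^+(p_-)\cap J^-(p_+)$. Suppose that $q\ne\tilde q$ have the same graph. A null geodesic from $q$ to a point of the graph other than $q,\tilde q$ has a final segment in the graph. By (SC), $\tilde q$ lies on this geodesic or its extension, and we may assume that $q\le\tilde q$. Every point of the graph is in $J^+(\tilde q)\setminus I^+(q)$. By (SC) again, the whole three-dimensional graph lies on this one geodesic, which is absurd.

Both facts hold in $M'$ too. Hence \eqref{times} defines a bijection $\Psi:D\to D'$, $q\mapsto q'$. By compactness and the continuity of arrival times, $\Psi$ is a homeomorphism. It is the identity on each $O$, as we see by taking two rays which start near $q\in O$.

Call $a$ \emph{regular} for $q$ if $\mu_a(\tau_a(q))$ differs from $q$, is joined to $q$ by a unique null geodesic, and is not conjugate to $q$ along it. Regular values are dense: move any point of the graph other than $q$ slightly back along a null geodesic from $q$, and use (SC). Let $a$ be regular. For $(\tilde q,\tilde a)$ near $(q,a)$, all the connecting null geodesics are close to the given one, by compactness. So $s=\tau_{\tilde a}(\tilde q)$ solves
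\[
\big\langle\exp_{\tilde q}^{-1}\mu_{\tilde a}(s),\ \exp_{\tilde q}^{-1}\mu_{\tilde a}(s)\big\rangle=0
\]
for a smooth local branch of $\exp^{-1}$. The $s$-derivative of the left side is non-zero, since $\mu_{\tilde a}$ is time-like. It follows that regular values form an open set, that $\tau_a$ is smooth near $q$, and that $d\tau_a(q)$ is a non-zero multiple of the initial covector of the geodesic. As $a$ runs over an open set of regular values, these directions fill an open set of null directions, because $\exp_q$ is a local diffeomorphism there.

Now take an open set of values $a$ which are regular for both $q$ and $q'$. Four of the functions $\tau'_a$ form coordinates at $q'$, and $\tau'_a\circ\Psi=\tau_a$. Thus $\Psi$ is smooth, and by symmetry it is a diffeomorphism. Since $\Psi^*d\tau'_a=d\tau_a$, the dual metrics of $\hat g$ and $\Psi^*\hat g'$ vanish on a common open piece of null cone. So they are proportional, and
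\[
\Psi^*\hat g'=\Omega^2\hat g\quad\text{on }D,
\]
where $\Omega>0$ is smooth and equals $1$ on each $O$.

\smallskip
\textbf{Step 3: The conformal factor.} Identify $D'$ with $D$ by $\Psi$. Given $q\in D$, take an admissible pair which first meets at $q$. Take $z=\mu_a(\tau_a(q))$ off both rays, with $a$ so small that $z$ lies in one of the sets $O$. Choose a clean configuration by Lemma \ref{clean}.

Causal curves between points of $D$ stay in $D$, in either space-time. By Lemma \ref{prop}(c), the configuration is therefore clean for $\hat g'$ as well. It has the same covectors and Lagrangians, and the same $\nu_0$ may be used in \eqref{key}. Since $\Omega=1$ at the $y_j$ and at $z$, Lemma \ref{prop}(c) and \eqref{amp} give
\[
\alpha'_j=\Omega(q)^{-1}\alpha_j\quad(j=1,2,3),\qquad \alpha'_0=\Omega(q)^3\alpha_0,\qquad \A'=\Omega(q)^{-2}\A .
\]
Hence
\[
\sigma(h'_{123})(\nu_0,\nu_0)=\Omega(q)^{-2}\,\sigma(h_{123})(\nu_0,\nu_0).
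\]
The two symbols are equal by Lemma \ref{gauge}, and non-zero by \eqref{key}. Thus $\Omega(q)=1$.
\end{proof}

\section{The Einstein-scalar field equations}\label{scal}

The stress-energy tensor of scalar fields contains $d\psi$, so it does not satisfy (A2). The proof nevertheless applies, and gives \cite[Theorem 8.2]{UW}. In this model (S2) is automatic. The stability condition assumed there \cite[Definition 8.1]{UW} also allows us to prescribe the symbol of $\partial_\eps\F^\Psi_\eps|_{\eps=0}$ at $(y_j,\eta_j)$. We take it to be zero.

The only new derivative term in \eqref{red} is $-2\sum_ld\psi_l\otimes d\psi_l$, in the equation for $h$. It does not affect Lemma \ref{prop}(a) or Lemma \ref{wf}. It makes the transport equation triangular, as noted in \cite{KLOU}: if the matter part of a symbol vanishes at one point of a bicharacteristic, then it vanishes along it, and the metric part obeys Lemma \ref{prop}(b). In the matter equation, every nonlinear term with two derivatives contains a matter factor. By induction on $|I|$, the matter parts of all the symbols in the proof of Proposition \ref{symb} vanish. So the new term contributes nothing to \eqref{key}, and Sections \ref{fermi} and \ref{inv} apply unchanged.

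\end{document}
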